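\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{The Chern-Gauss-Bonnet integral of non-compact four-manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Cohn-Vossen inequality fails for complete four-manifolds of positive Ricci curvature, which answers a question of Yau in the negative. It fails even if the Chern-Gauss-Bonnet integrand is everywhere positive. Moreover, no bound in terms of the topology can take its place: there are complete metrics on $\RR^4$ with positive Ricci curvature and Euclidean volume growth whose Chern-Gauss-Bonnet integral converges absolutely and is arbitrarily large. The excess is carried to infinity along thin tubes in which the metric oscillates.
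\end{abstract}

\section{Introduction}

On a complete non-compact surface of finite topology and finite total curvature, the Gauss-Bonnet formula is replaced by the inequality of Cohn-Vossen \cite{CV},
\begin{equation*}
\int_M K_g\,dV_g\le 2\pi\chi(M).
\end{equation*}
In dimension four, the role of $K_g\,dV_g$ is played by the Chern-Gauss-Bonnet form
\begin{equation*}
\cE(g):=\tfrac18\big(|\Rm_g|^2-4|\Rc_g|^2+\R_g^2\big)\,dV_g,
\end{equation*}
whose integral over a closed manifold is $4\pi^2\chi(M)$. The basic question in the non-compact case is under which curvature assumptions a complete metric with integrable $\cE(g)$ satisfies
\begin{equation}\label{eq.CV}
\int_M\cE(g)\le 4\pi^2\chi(M).
\end{equation}

One line of results rests on convexity. Poor \cite{Po} and Walter \cite{Wa} proved \eqref{eq.CV} for non-negative sectional curvature, and Greene-Wu \cite{GW} needed a sign on the sectional curvature only outside a compact set. Another line rests on conformal geometry. Chang-Qing-Yang \cite{CQY1,CQY2} considered conformally flat ends with finite total $Q$ curvature and non-negative scalar curvature. They proved the $Q$ curvature version of \eqref{eq.CV} and identified the deficit as a sum of isoperimetric ratios. Buzano-Nguyen \cite{BN} extended this formula to metrics with isolated singular points. The two lines meet in recent work of Li-Xu \cite{LX}, who show that complete normal conformal metrics on $\RR^n$ with $Q\ge0$ have non-negative sectional curvature.

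In \cite[Problem 11]{Yau}, Yau asked for higher-dimensional versions of Cohn-Vossen's inequality, and in particular what becomes of Poor's theorem if only the \emph{Ricci} curvature is non-negative. To our knowledge this has remained open in dimension four. The standard examples support \eqref{eq.CV}. For instance, if $M$ is smoothly asymptotic to the cone over a closed $3$-manifold $L$, the deficit is $\int_L(\frac12\R_L-1)$, which is positive because $\Rc_L\ge2$.

We show that the inequality is nevertheless false. Recall that positive sectional curvature implies both $\Rc>0$ and, by an observation of Milnor \cite{Ch}, $\cE>0$. Our first result says that these two conditions together are not enough.

\begin{thm}[Failure of the Cohn-Vossen inequality]\label{thm.one}
There is a smooth complete metric $g$ on $\RR^4$, bi-Lipschitz homeomorphic to Euclidean space, such that $\Rc_g>0$ and $\cE(g)>0$ everywhere and
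\begin{equation*}
4\pi^2\chi(\RR^4)<\int_{\RR^4}\cE(g)<\infty.
\end{equation*}
\end{thm}

The excess in this example is small. Our main result shows that it can be accumulated without limit.

\begin{thm}[Positive Ricci curvature gives no bound]\label{thm.main}
For every $\Lambda>0$ there are smooth complete metrics $g_+$ and $g_-$ on $\RR^4$ with positive Ricci curvature, Euclidean volume growth and $\int|\cE(g_\pm)|<\infty$, such that
\begin{equation*}
\int_{\RR^4}\cE(g_+)>\Lambda,\qquad \int_{\RR^4}\cE(g_-)<-\Lambda.
\end{equation*}
\end{thm}

\begin{rem}
Away from finitely many rays, $g_+$ and $g_-$ are asymptotic to the same cone, and the isoperimetric ratios of their cross-sections have the same limit. So these ratios do not determine the deficit, in contrast to \cite{CQY1,CQY2,BN}. Taking products with positively curved planes, one obtains Theorem \ref{thm.main} on $\RR^{2m}$ for all $m\ge2$. Our results say nothing about non-negative sectional curvature in higher dimensions.
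\end{rem}

The mechanism is as follows. For a metric $dt^2+\gamma_t$, the Chern-Gauss-Bonnet boundary term of a slice contains the cubic expression $-\det K$, where $K=\frac12\partial_t\gamma_t$, while $\Rc(\partial_t,\partial_t)$ only sees $|K|^2$. We let $\gamma_t$ oscillate on $\RR^3$ so that $\det K$ has non-zero mean, and we restore positive Ricci curvature by a superharmonic factor in front of $dt^2$. On its own, this factor would make $\cE$ non-integrable. The key point is that the quadratic effect of the oscillation on $\cE$ has the right sign to cancel it. If the slices are nearly flat, the cancellation costs less Ricci curvature than the factor provides. We call the resulting metric on $\RR\times\RR^3$ a \emph{string}.

Several tools are borrowed. Superharmonic warping factors are a standard source of positive Ricci curvature, going back to Nabonnand \cite{Nab}. The oscillations use the rank-one decomposition of Nash \cite{Na} and divergence correctors as in De Lellis-Sz\'ekelyhidi \cite{DS}. The gluing constructions adapt ideas of Perelman \cite{Pe} and Colding-Naber \cite{CN}.

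We proceed as follows. Section \ref{sect.var} contains the variation formulas for $\cE$. In Section \ref{sect.approx} we construct a string up to errors of third order, and in Section \ref{sect.exact} we remove these errors. In Section \ref{sect.double} we prove Theorem \ref{thm.one} by doubling a convex domain in a string. In Section \ref{sect.many} we glue arbitrarily many strings into a cone and obtain Theorem \ref{thm.main}.

\section{The Chern-Gauss-Bonnet form near a product metric}\label{sect.var}

For symmetric $2$-tensors in dimension three, let $\cof h$ be the cofactor tensor and put $h\times k=\cof(h+k)-\cof h-\cof k$. The expression $\langle h\times k,l\rangle$ is symmetric in its three arguments, $\langle\cof h,h\rangle=3\det h$, and $\tr\cof h=-\frac12|h|^2$ if $\tr h=0$.

A unit vector $e$ on a four-manifold splits $\Lambda^2$ into $e\wedge e^\perp$ and $\Lambda^2e^\perp$, and we identify both with $e^\perp$. Let $R^\perp$ and $R^\top$ be the corresponding diagonal blocks of the curvature operator and $M$ the off-diagonal block. Then
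\begin{equation}\label{eq.block}
\cE(g)=\big(\langle R^\perp,R^\top\rangle+\tr M^2\big)\,dV_g.
\end{equation}
On the boundary of a compact domain $\Omega$, let $e$ be the outward normal and $A$ the second fundamental form, positive for convex domains. The Chern-Gauss-Bonnet formula reads
\begin{equation}\label{eq.CGB}
4\pi^2\chi(\Omega)=\int_\Omega\cE(g)+\int_{\partial\Omega}\cB(g),\qquad \cB(g):=\big(\langle A,R^\top\rangle+2\det A\big)\,d\sigma_g .
\end{equation}

Put $\sP_g(h,k)=({*}\Rm{*})^{acbd}h_{ab}k_{cd}$, where the double dual is normalised by $({*}\Rm{*})_{1212}=\sec(e_3,e_4)$. The first variation of $\cE$ is given by the classical identity
\begin{equation}\label{eq.var}
\int\psi\,D\cE_g(h)=-\frac12\int\sP_g(h,\nabla_g^2\psi)\,dV_g,
\end{equation}
valid if $\psi$ or $h$ has compact support. Indeed, $\cE=\frac18\epsilon_{abcd}\Omega^{ab}\wedge\Omega^{cd}$ in terms of curvature forms. Its variation is $\frac14d(\epsilon_{abcd}\dot\omega^{ab}\wedge\Omega^{cd})$ with $\dot\omega_{ab}(e_c)=\frac12(\nabla_bh_{ac}-\nabla_ah_{bc})$, and one integrates by parts twice using the Bianchi identity. By approximation, \eqref{eq.CGB} and \eqref{eq.var} hold for $C^2$ metrics.

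Now let $g_0=dt^2+\gamma$ be a product metric on $\RR\times\RR^3$ and put $G=\frac12\R_\gamma\gamma-\Rc_\gamma$. This tensor is divergence-free, and $G(e,e)$ is the sectional curvature of the plane $e^\perp$. The operators $\tr$, $\dv$ and $\Delta$ refer to $\gamma$, a dot denotes $\partial_t$, and we identify $4$-forms with functions using $dV_{g_0}$. We have $\cE(g_0)=0$ and
\begin{equation*}
\sP_{g_0}(h,k)=h_{tt}\langle G,k\rangle+k_{tt}\langle G,h\rangle-2G(h_{t\cdot},k_{t\cdot}).
\end{equation*}
Hence $\cL:=D\cE_{g_0}$ is given by
\begin{equation}\label{eq.L}
\cL h=-\tfrac12\dv(G\nabla h_{tt})-\tfrac12\partial_t^2\langle G,h\rangle+\partial_t\dv(Gh_{t\cdot}).
\end{equation}

\begin{defn}[Polarised tensors]
A symmetric $2$-tensor $u$ on $\RR\times\RR^3$ is \emph{spatial} if $u(\partial_t,\cdot)=0$. It is \emph{polarised} if in addition it takes values in $\Pi:=\{Z:\tr Z=\langle G,Z\rangle=0\}$.
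\end{defn}

For polarised $u$ we have $\sP_{g_0}(u,\cdot)=0$, and thus $\cL u=0$. For spatial $H$ let $\sP'_H=\frac{d}{ds}\big|_{s=0}\sP_{g_0+sH}$. A metric $dt^2+\gamma_t$ has $\sP(u,k)=\langle R^\perp\times u,k\rangle$ for spatial $u,k$, where $R^\perp=-\frac12\ddot\gamma_t+\frac14\dot\gamma_t\gamma_t^{-1}\dot\gamma_t$. Therefore
\begin{equation}\label{eq.Pprime}
\sP'_H(u,k)=-\tfrac12\langle\ddot H\times u,k\rangle\qquad\text{for spatial }u,k.
\end{equation}
We write $\cQ=D^2\cE_{g_0}$. A bar denotes the mean of a quantity that is periodic in $t$.

\begin{lemma}\label{lemma.Q}
Let $H$ and $u$ be polarised. If $u$ has compact support, then
\begin{equation*}
\int\cQ(H,u)=\int t\,\cQ(H,u)=0,\qquad \int_\RR\cQ(H,u)\,dt=\tfrac14\dv\dv\int_\RR\ddot H\times u\,dt.
\end{equation*}
If $H$ is periodic in $t$, locally in $x$, and $K=\frac12\dot H$, then $\frac12\overline{\cQ(H,H)}=-\dv\dv\overline{\cof K}$.
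\end{lemma}

\begin{proof}
Since $\sP_{g_0}(u,\cdot)=0$, differentiating \eqref{eq.var} gives $\int\psi\,\cQ(H,u)=-\frac12\int\sP'_H(u,\nabla^2_{g_0}\psi)$. Take $\psi=1$, $\psi=t$ and $\psi=\psi(x)$, and use \eqref{eq.Pprime}. In the periodic case, argue on the quotient by a period and note that $\overline{\ddot H\times H}=-\overline{\dot H\times\dot H}=-8\,\overline{\cof K}$.
\end{proof}

\section{Approximate strings}\label{sect.approx}

Let $0<\sigma\le\frac1{100}$ and $0<\kappa\le\frac12$. On $\RR^3$ we put
\begin{gather*}
r=(1+|x|^2)^{1/2},\qquad n=r^{-1/2},\qquad \varrho=r-\tfrac12r^{1-\sigma},\\
\gamma_*=|dx|^2+\kappa\,d\varrho^2,\qquad \gamma_\infty=|dx|^2+\kappa\,(d|x|)^2 .
\end{gather*}
If $\Rc_\gamma>0$, commuting derivatives shows that every vector field $W$ satisfies
\begin{equation}\label{eq.antidiv}
\dv\dv\mathcal S(W)=\dv W,\qquad\text{where }\ \mathcal S(W):=\operatorname{sym}\nabla X-(\dv X)\gamma,\quad X=\Rc_\gamma^{-1}W.
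\end{equation}

\begin{lemma}\label{lemma.back}
For small $\kappa$ there are a metric $\gamma$ on $\RR^3$, equal to $\gamma_*$ outside a compact set, and a positive definite tensor $S$ with the following properties.
\begin{enumerate}
\item[(i)] We have $G,\Rc_\gamma\ge cr^{-2-\sigma}\gamma$ and $\nabla^2\varrho\ge cr^{-1-\sigma}\gamma$. The trace-free part of $G$ has norm at least $cr^{-2}$.
\item[(ii)] We have $\dv\dv S=\dv(G\nabla n)$ and $-\Delta n-2\tr S\ge\frac18r^{-5/2}$.
\item[(iii)] For $|x|\ge1$ we have $r^j|\partial^j(\gamma-\gamma_\infty)|\le C_jr^{-\sigma}$. As $R\to\infty$, the matrix $R^{5/2}S_{ij}(Rx)$ converges smoothly on $\RR^3\setminus\{0\}$ to a positive definite limit.
\end{enumerate}
\end{lemma}

\begin{proof}
The metric $\gamma_*$ is induced on the convex graph of $\sqrt\kappa\varrho$. Its radial principal curvature is comparable to $\sqrt\kappa\,r^{-1-\sigma}$, and the other two are comparable to $\sqrt\kappa\,r^{-1}$. This gives (i) for $\gamma_*$, except that the last assertion holds only for large $r$.

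Let $\tau$ be the radial function with $\nabla\tau=G\nabla n$, with respect to $\gamma_*$, which vanishes at infinity. The radial eigenvalue of $G$ is comparable to $\kappa r^{-2}$ and $n$ is decreasing, so $\tau$ is positive and comparable to $\kappa r^{-5/2}$. The Euclidean Laplacian of $n$ is at most $-\frac14r^{-5/2}$. Hence $-\Delta n-6\tau\ge(\frac14-C\kappa)r^{-5/2}$, and $(\gamma_*,\tau\gamma_*)$ satisfies (ii), with room to spare, and (iii).

The vanishing of the trace-free Ricci tensor is a condition of codimension five on the $2$-jet of a metric. By Thom's transversality theorem, it holds nowhere for some arbitrarily $C^\infty$-small, compactly supported perturbation $\gamma$ of $\gamma_*$. With respect to $\gamma$, the field $G\nabla n-\nabla\tau$ is small and compactly supported. So we can take $S=\tau\gamma+\mathcal S(G\nabla n-\nabla\tau)$.
\end{proof}

We fix $\gamma$ and $g_0=dt^2+\gamma$, and introduce two conventions for this section and the next.

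First, unless stated otherwise, estimates near a point where $r=r_0$ are written in \emph{rescaled units}: we divide the coordinates by $r_0$ and all metrics by $r_0^2$. This does not change the form $\cE$. In these units $\gamma$ is bounded in every $C^j$, we have $G,\Rc_\gamma\ge cr^{-\sigma}$, the tensors $\gamma$ and $G$ are uniformly linearly independent, and $S$ is comparable to $r^{-1/2}$.

Second, for a small parameter $\eps>0$ we put
\begin{equation*}
\delta=\eps r^{-1/4}.
\end{equation*}
We write $X\lesssim Y$, or $X=O^*(Y)$, if $|X|\le Cr^{\nu\sigma}Y$. Here $C$ is independent of $\eps$ and of the point, and $\nu$ depends only on the number of derivatives involved. Finitely many such estimates will be used, so we may assume that $\sigma$ was chosen with $\nu\sigma\le\frac1{100}$ in all of them. A quantity which is $O^*(\delta^{1/2})$ then tends to zero uniformly as $\eps\to0$. The remaining parameters are chosen in the order $\lambda_0$, $\eps$, and the constants in $\lesssim$ may depend on $\lambda_0$.

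\begin{lemma}\label{lemma.waves}
For every large $\lambda_0$ there is a smooth polarised tensor $H$, proportional to $\eps$, which is periodic in $t$ locally in $x$, with bounded rescaled period, such that $K=\frac12\dot H$ has the following properties.
\begin{enumerate}
\item[(i)] We have $\overline{\cof K}=-\eps^2S$ and $\int_{\RR^3}\overline{\det K}\,dV_\gamma=c_*\eps^3$. Here $c_*\neq0$, and its sign can be prescribed.
\item[(ii)] We have $\|H\|_{C^j}\lesssim\delta$. Moreover, $|K|\le C\delta$ and $|\dv K|^2\le C\lambda_0^{-1}r^{-\sigma}\delta^2$ with $C$ independent of $\lambda_0$.
\item[(iii)] Let a symmetric tensor $Y(x)$ and a function $\mu(x)$ be supported in a set $D$ of rescaled diameter at most $\frac12$, and let $I$ be an interval of rescaled length $\frac1{50}$. There is a polarised $u$, supported in $I\times D$ and linear in $(Y,\mu)$, with
\begin{equation*}
\int\ddot H\times u\,dt=Y,\qquad\int\langle\ddot H\times u,\dot H\rangle\,dt=\mu,\qquad\|u\|_{C^j}\lesssim\delta^{-1}\|Y\|_{C^j}+\delta^{-2}\|\mu\|_{C^j}.
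\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Directions.} Each space $\Pi_x$ has dimension four. Call a unit vector $\xi$ \emph{good} if the map $\Pi_x\to T_x\RR^3$, $Z\mapsto Z\xi$, is onto. If $\xi$ is not good, then $a\otimes\xi+\xi\otimes a$ lies in the span of $\gamma$ and $G$ for some $a\ne0$. Up to scale, this span has at most three singular elements, so all but finitely many $\xi$ are good. For good $\xi$ the kernel of the map is a line. It is spanned by a trace-free tensor $e$ on $\xi^\perp$, which we normalise by $\cof e=-2\xi\otimes\xi$.

A positive definite tensor is a positive combination of six linearly independent tensors $\xi_i\otimes\xi_i$: apply its square root to the axes of an icosahedron. After a small perturbation all $\xi_i$ are good. These conditions are open. We apply this to the limits in Lemma \ref{lemma.back}(iii) on $\{1\le|x|\le2\}$, which takes care of all large dyadic annuli, and then to the remaining compact set. We obtain a cover of $\RR^3$ by balls $B$ of radius comparable to $r$, with bounded overlap, and on each $B$ linear functions $\varphi_1,\dots,\varphi_6$ such that the vectors $\xi_i=\nabla\varphi_i/|\nabla\varphi_i|$ are good and
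\begin{equation*}
S=\sum_is_i\,\xi_i\otimes\xi_i,\qquad s_i\ge cr^{-1/2}.
\end{equation*}
All bounds are uniform in rescaled units. Let $e_i$ be the corresponding smooth sections of $\Pi$, and choose uniformly smooth $\chi_B\in C_c^\infty(B)$ with $\sum\chi_B^2=1$.

\emph{Step 2: Amplitudes.} We define sections $Z_m$ of $\Pi$ of three kinds. On $B$ let $\lambda=\lambda_B$ be the value of $\lambda_0r^\sigma$ at the centre, and put $X_i=(1-\lambda^{-1})^{1/2}\chi_Bs_i^{1/2}e_i$. Let $X_i'\in\Pi$ be the solution of least norm of $X_i'\nabla\varphi_i=-\dv X_i$. The sections of the first kind are
\begin{equation*}
X_i\cos\lambda\varphi_i+\lambda^{-1}X_i'\sin\lambda\varphi_i\qquad\text{and}\qquad X_i\sin\lambda\varphi_i-\lambda^{-1}X_i'\cos\lambda\varphi_i .
\end{equation*}
As $X_i\nabla\varphi_i=0$, their divergences are $O(\lambda^{-1}r^{-1/4})$. Their cofactors add up to $\cof X_i+\lambda^{-2}\cof X_i'$.

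There are two sections of the second kind, both equal to $\Xi=\pm\lambda_0^{-1}\Xi_0$. Here $\Xi_0$ is a fixed compactly supported section of $\Pi$ with $\int\det\Xi_0>0$. It exists because, in an eigenbasis of $G$, the matrix with zero diagonal and all other entries one lies in $\Pi_x$ and has determinant two.

Summing over the first two kinds, we find
\begin{equation*}
S':=S+\tfrac12\sum\cof Z_m=\Big(\sum_B\lambda_B^{-1}\chi_B^2\Big)S+O(\lambda^{-2}r^{-1/2})
\end{equation*}
in every $C^j$. So for large $\lambda_0$ we have $S'=\sum s_i'\,\xi_i\otimes\xi_i$ on $B$, where $\lambda r^{1/2}s_i'$ is bounded below and bounded in every $C^j$. The sections of the third kind are $\chi_B(s_i')^{1/2}e_i$. Their divergences are $O(\lambda^{-1/2}r^{-1/4})$. The sum of $\frac12\cof Z_m$ over all three kinds is exactly $-S$.

\emph{Step 3: Frequencies.} Each support meets boundedly many others. Hence we can choose frequencies $k_m$ which, in the original units, are powers of ten comparable to $1/r$, and which are distinct whenever the supports meet. We make one exception: the two sections of the second kind get frequencies $k_*$ and $2k_*$, where $k_*$ is such a power of ten. Put
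\begin{equation*}
H=2\eps\sum_mk_m^{-1}Z_m\sin k_mt,\qquad K=\eps\sum_mZ_m\cos k_mt .
\end{equation*}
Then (ii) and the first part of (i) hold. The only relation $k_a+k_b=k_c$ among the frequencies present at a point is $k_*+k_*=2k_*$. Thus $\overline{\det K}=\frac34\eps^3\det\Xi$, which completes (i).

For (iii), consider the frequencies present over $D$, together with their sums and positive differences. In rescaled units these numbers $\omega$ are bounded, and uniformly separated from each other and from zero. So for each $m$ of the third kind there are $\zeta_m,\zeta_m'\in C_c^\infty(I)$, uniformly bounded in $C^j$, such that $\int\zeta_m\sin k_mt\,dt=\int\zeta'_m\sin2k_mt\,dt=1$, while their integrals against all other $\sin\omega t$ vanish. Let $\pi$ be the orthogonal projection onto $\Pi$, and put
\begin{equation*}
u=\sum_{m\text{ of the third kind}}\big(a_m(x)\,\zeta_m(t)\,Z_m+b(x)\,\zeta_m'(t)\,\pi(\cof Z_m)\big).
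\end{equation*}
We have $\ddot H\times\dot H=4\partial_t\cof K$. On the support of $Z_m$, the frequency $k_m$ does not occur in $\cof K$. The frequency $2k_m$ does not occur in $H$, and occurs in $\cof K$ only through $\cof Z_m$. Therefore
\begin{equation*}
\int\ddot H\times u\,dt=-4\eps\sum k_ma_m\cof Z_m,\qquad\int\langle\ddot H\times u,\dot H\rangle\,dt=-4\eps^2b\sum k_m|\pi(\cof Z_m)|^2 .
\end{equation*}
At each point some $|\chi_B|$ is bounded below, and the six corresponding tensors $\lambda r^{1/2}\cof Z_m$ form a uniformly non-degenerate basis of the symmetric tensors. We can thus solve for $b$, and for the $(a_m)$ of least norm, with the stated bounds.
\end{proof}

\begin{lemma}\label{lemma.second}
There is a spatial tensor $H_2$ with $\|H_2\|_{C^j}\lesssim\delta^2$ such that
\begin{equation}\label{eq.H2}
-\tfrac12\partial_t^2\big(\tr H_2-\tfrac12|H|^2\big)-|K|^2=-2\eps^2\tr S,
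\end{equation}
and such that, with $h_2=2\eps^2n\,dt^2+H_2$, the metric $g_1=g_0+H+h_2$ satisfies
\begin{equation}\label{eq.initial}
\cE(g_1)=\partial_t^2V+\dv W,\qquad\|V\|_{C^j}+\|W\|_{C^j}\lesssim\delta^3 .
\end{equation}
\end{lemma}

\begin{proof}
Besides \eqref{eq.H2}, we impose $\cL h_2+\frac12\cQ(H,H)=0$. By \eqref{eq.L}, this means
\begin{equation*}
\tfrac12\partial_t^2\langle G,H_2\rangle=\tfrac12\cQ(H,H)-\eps^2\dv(G\nabla n).
\end{equation*}
The right hand side has mean zero by Lemmas \ref{lemma.Q}, \ref{lemma.back}(ii) and \ref{lemma.waves}(i). Likewise $\overline{|K|^2}=-2\tr\overline{\cof K}=2\eps^2\tr S$. So the two equations have unique periodic solutions $\tr H_2$ and $\langle G,H_2\rangle$ of mean zero. These determine $H_2$ in the span of $\gamma$ and $G$.

Integrating \eqref{eq.var} along a segment shows that $\cE(g_0+h)$ is the $g_0$-divergence of a vector field $\mathcal W(h)$, which is a smooth function of $x$ and the $3$-jet of $h$. Consider $\mathcal W(\vartheta H+\vartheta^2h_2)$. Its Taylor polynomial of degree two in $\vartheta$ is divergence-free, because $\cL H=0$ and $\cL h_2+\frac12\cQ(H,H)=0$. The remainder $(W^t,W)$ at $\vartheta=1$ is periodic and $O^*(\delta^3)$ in $C^j$. Let $V$ be the primitive in $t$ of $W^t-\overline{W^t}$ with mean zero.
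\end{proof}

\section{Exact strings}\label{sect.exact}

The following theorem, stated in the original units, contains everything that the later sections need.

\begin{thm}[Existence of strings]\label{thm.string}
For every small $\eps>0$ there are a $C^2$ metric $g$ on $\RR\times\RR^3$ and a number $\Phi>0$ with the following properties.
\begin{enumerate}
\item[(a)] We have $r^j|\partial^j(g-g_0)|\le C\eps r^{-1/5}$ for $j\le2$, and $|\nabla_g^2t|\le C\eps r^{-5/4}$, with $C$ independent of $\eps$.
\item[(b)] We have $\Rc_g\ge c\eps^2r^{-5/2}g$.
\item[(c)] The form $\cE(g)$ is positive and integrable.
\item[(d)] Let $g_U=g_0+\chi(t/U)(g-g_0)$, where $\chi$ is a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then for every $b>0$
\begin{equation*}
\limsup_{U\to\infty}\int_{\{t\ge U,\ |x|\le bt\}}\cE(g_U)\le-\Phi .
\end{equation*}
\item[(e)] For large $T$ there is a metric $g^T$ on $\{|x|\le t\}$ which equals $g_0+2\eps^2n\,dt^2$ for $t\le2T$ and $g$ for $t\ge3T$. It satisfies (a) and $\Rc_{g^T}\ge c\eps^2r^{-5/2}-Ct^{-2-\sigma}$, uniformly in $T$.
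\end{enumerate}
There is a second such metric for which instead the lower limit in (d) is at least $\Phi$.
\end{thm}

We will correct $g_1$ cube by cube. For $z\in\RR\times\RR^3$, let $Q_z^a$ be the closed cube with centre $z$ and half side $a\,r(z)/100$. Choose a discrete set of centres such that the $Q_z^1$ cover and the $Q_z^6$ have bounded overlap, and a uniformly smooth partition of unity $\chi_z$ supported in the $Q_z^2$. On $Q_z^6$ we use rescaled coordinates centred at $z$. We fix uniformly smooth functions $\phi_z$, supported in $Q_z^1$, with $\int\phi_z=0$ and $\int t\phi_z=1$. The symbol $\|\cdot\|$ denotes the $C^{2,1/2}$ norm of a tensor and the $C^{0,1/2}$ norm of a $4$-form.

\begin{lemma}\label{lemma.linear}
Let $F$ be supported in $Q_z^3$, with $\int F=0$ and $\int tF=\mu$. There are a polarised tensor $u$ and a symmetric tensor $v$, supported in $Q^5_z$ and linear in $F$, such that
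\begin{gather*}
\cL v+\cQ(H,u)=F-\mu\phi_z,\qquad\tfrac18\int\langle\ddot H\times u,\dot H\rangle=\mu,\\
\delta\|u\|+\|v\|\lesssim\|F\|+\delta^{-1}|\mu| .
\end{gather*}
The map $F\mapsto(u,v)$ is also bounded from $C^{0,1/4}$ to $C^{2,1/4}$.
\end{lemma}

\begin{proof}
We first gain regularity. By \eqref{eq.L}, we have $\cL(2wg_0)=-\dv(G\nabla w)-(\tr G)\ddot w$. This operator has a coefficient matrix $a$ which is bounded in every $C^j$ and satisfies $a\ge cr^{-\sigma}$. Let $w\in H^1_0(Q_z^6)$ solve $\cL(2wg_0)=F-\mu\phi_z$. The energy estimate gives $\|w\|_{H^1}\lesssim\|F\|$. Near a point $y_0$, the substitution $y=y_0+c'r^{-\sigma}a(y_0)^{1/2}y'$ produces, up to a constant factor, a uniformly elliptic operator with uniformly smooth coefficients on the unit ball. Hence the interior Schauder estimates lose only powers of $r^\sigma$. Let $v_1$ be the product of $2wg_0$ with a fixed cut-off function, equal to one on $Q_z^4$ and supported in $Q_z^5$. Then $\|v_1\|\lesssim\|F\|$, and
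\begin{equation*}
F_1:=F-\mu\phi_z-\cL v_1
\end{equation*}
is smooth, with $\|F_1\|_{C^j}\lesssim\|F\|$ for every $j$. By \eqref{eq.var}, $\int F_1=\int tF_1=0$.

We use twice that a smooth function of integral zero supported in a cube is the divergence of a vector field supported in that cube. Successive integration in each variable gives such a field, linearly and with the same $C^j$ bounds.

Write $\int F_1\,dt=\dv W$. Apply Lemma \ref{lemma.waves}(iii) with $Y=4\mathcal S(W)$ and with a multiple of a fixed bump function of integral $8\mu$. This defines $u$, and $\delta\|u\|_{C^j}\lesssim\|F\|+\delta^{-1}|\mu|$. By Lemma \ref{lemma.Q} and \eqref{eq.antidiv}, the function $F_2=F_1-\cQ(H,u)$ satisfies $\int F_2\,dt=0$ for each $x$, and $\int tF_2=0$. Its primitive in $t$ is therefore supported in $Q_z^5$ and has integral zero, so $F_2=\partial_t(\partial_tf+\dv X)$. Define $v_2$ by $(v_2)_{tt}=0$, by $(v_2)_{t\cdot}=G^{-1}X$, and by the spatial part $-2f\gamma/\tr G$. Then $\cL v_2=F_2$ by \eqref{eq.L}, and we set $v=v_1+v_2$.
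\end{proof}

\begin{lemma}\label{lemma.expand}
Let $g=g_0+sH+u+v$, where $0\le s\le1$, $u$ is polarised, $\|u\|\lesssim\delta^{3/2}$ and $\|v\|\lesssim\delta^2$. For polarised $u'$ and arbitrary $v'$ we have
\begin{align}
\big\|D\cE_g(u'+v')-\cL v'-s\cQ(H,u')\big\|&\lesssim\delta^{3/2}\|u'\|+\delta\|v'\|,\label{eq.exp1}\\
\big|-\tfrac12\sP_g(u'+v',\nabla_g^2t)\,dV_g-\tfrac{s^2}8\langle\ddot H\times u',\dot H\rangle\big|&\lesssim\delta^{5/2}|u'|+\delta^2|v'|.\label{eq.exp2}
\end{align}
\end{lemma}

\begin{proof}
The first estimate is Taylor's formula together with $\cL u'=0$. For the second, note that
\begin{equation}\label{eq.hesst}
\nabla_g^2t=\tfrac12(s\dot H+\dot u)+O^*(\delta^2).
\end{equation}
The leading term is polarised, so $\sP_g(v',\nabla^2_gt)=O^*(\delta^2|v'|)$. Moreover, $\sP_g(u',\cdot)=s\sP'_H(u',\cdot)+O^*(\delta^{3/2}|u'|)$. Now use \eqref{eq.Pprime}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.string}]
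\emph{Step 1: Prescribing $\cE$.} In the original units, let $f_*=\eps^4r^{-4}\tanh(t/r)$. The function $\partial_tf_*$ is positive and integrable, and in rescaled units $f_*=O(\delta^4)$. We will solve $\cE(g)=\partial_tf_*$, which gives (c). By \eqref{eq.initial},
\begin{equation*}
\cE(g_1)-\partial_tf_*=\sum_zF_z^0,\qquad F_z^0:=\partial_t^2(\chi_zV)+\dv(\chi_zW)-\partial_t(\chi_zf_*).
\end{equation*}
Each $N=F_z^0$ is supported in $Q_z^3$ and satisfies
\begin{equation}\label{eq.small}
\int N=0,\qquad\|N\|\lesssim\delta^3,\qquad\Big|\int tN\Big|\lesssim\delta^4 .
\end{equation}

Let $\mathcal C$ be the set of families $(F_z)$ with $F_z$ supported in $Q_z^3$ and
\begin{equation*}
\int F_z=0,\qquad\|F_z\|\le\delta(z)^{5/2},\qquad\Big|\int tF_z\Big|\le\delta(z)^{7/2}.
\end{equation*}
For such a family, Lemma \ref{lemma.linear} gives $u_z$, $v_z$ with $\|u_z\|\lesssim\delta^{3/2}$ and $\|v_z\|\lesssim\delta^{5/2}$. Put $u=\sum u_z$, $v=\sum v_z$ and $g=g_1+u+v$. Then
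\begin{equation*}
\cE(g)-\cE(g_1)=\sum_z(F_z+N_z),\qquad N_z:=\int_0^1D\cE_{g_1+s(u+v)}(u_z+v_z)\,ds-F_z .
\end{equation*}
The form $N_z$ is supported in $Q_z^5$ and satisfies \eqref{eq.small}. The first condition is \eqref{eq.var} with $\psi=1$, the second follows from \eqref{eq.exp1}, and the third follows from \eqref{eq.var} with $\psi=t$ and \eqref{eq.exp2}.

Next we split $N_z$ linearly into pieces $N_{z,z'}$, supported in the neighbouring cubes $Q^3_{z'}$, which still satisfy \eqref{eq.small}. Assign $(\int tN_z)\phi_z$ to the cube $Q^3_z$. The rest is orthogonal to $1$ and $t$, and we cut it up with the $\chi_{z'}$. Join two of the centres involved if their cubes $Q^2$ meet, and choose a spanning tree of this connected graph of bounded size. For each edge, the intersection of the two cubes $Q^3$ carries two uniformly smooth functions dual to $1$ and $t$. Starting from the leaves, we use these functions to pass the integrals of each piece against $1$ and $t$ on to its parent. In the end all these integrals vanish, including those at the root, since their sums are zero.

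For small $\eps$, the map
\begin{equation*}
(F_z)\longmapsto\Big(-F_z^0-\sum_{z'}N_{z',z}\Big)
\end{equation*}
therefore sends $\mathcal C$ to itself. In the product of the $C^{0,1/4}$ topologies, $\mathcal C$ is convex and compact. The map is continuous, as each component depends continuously on finitely many $F_z$. The Schauder-Tychonoff theorem gives a fixed point, and for it $\cE(g)=\partial_tf_*$. Property (a) follows from the bounds on $H,h_2,u,v$, from \eqref{eq.hesst}, and from $|K|\le C\delta$.

\emph{Step 2: Ricci curvature.} For a constant $\vartheta\in[0,1]$ consider
\begin{equation}\label{eq.theta}
g_0+2\eps^2n\,dt^2+\vartheta(H+u+v)+\vartheta^2H_2 .
\end{equation}
A metric $dt^2+\gamma_t$ has $\Rc_{tt}=-\frac12\partial_t^2\log\det\gamma_t-\frac14|\dot\gamma_t|^2$. In particular, a polarised tensor $h$ does not change $\Rc_{tt}$ to first order. By the Codazzi equation it changes $\Rc_{t\cdot}$ by $\frac12\dv\dot h$. The term $2\eps^2n\,dt^2$ changes $\Rc_{tt}$ by $-\eps^2\Delta n$ to first order. Using \eqref{eq.H2}, we find for the metric \eqref{eq.theta}
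\begin{align*}
\Rc_{tt}&=\eps^2(-\Delta n-2\vartheta^2\tr S)+O^*(\delta^{5/2}),\\
\Rc_{t\cdot}&=\vartheta\dv K+O^*(\delta^{3/2}),\\
\Rc_{ij}&=(\Rc_\gamma)_{ij}+O^*(\delta).
\end{align*}
The main terms of the diagonal blocks are at least $c\delta^2$ and $cr^{-\sigma}$, with $c$ independent of $\lambda_0$, while $|\dv K|^2\le C\lambda_0^{-1}r^{-\sigma}\delta^2$. Fixing $\lambda_0$ large and then taking $\eps$ small, we get $\Rc\ge c\delta^2$. For $\vartheta=1$ this is (b).

For (e), let $\vartheta$ in \eqref{eq.theta} be a function of $t/T$ which rises from $0$ to $1$ on $2T\le t\le3T$. The tensor $\vartheta(H+u)$ is still polarised, and the rescaled derivatives of $\vartheta$ are $O(r/T)$. So (a) persists, and the new errors in $\Rc_{tt}$ and $\Rc_{t\cdot}$ are $O^*(\delta^2r/T)$ and $O^*(\delta r/T)$. For large $T$ they are negligible where $r\le T^{19/20}$. Where $r\ge T^{19/20}$, property (a) and $\Rc_{g_0}\ge0$ give $\Rc\ge-Cr^{-11/5}\ge-CT^{-2-\sigma}$ in the original units.

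\emph{Step 3: The flux.} Let $h=g-g_0$, $g_s=g_0+sh$ and
\begin{equation*}
J=-\frac12\int_0^1\sP_{g_s}(h,\nabla^2_{g_s}t)\,\frac{dV_{g_s}}{dV_{g_0}}\,ds .
\end{equation*}
By \eqref{eq.exp2} with $u'=H+u$ and $v'=h_2+v$,
\begin{equation*}
J=\tfrac1{24}\langle H,\partial_t\cof\dot H\rangle+O^*(\delta^{7/2}).
\end{equation*}
The first term is periodic, with mean $-\frac18\overline{\det\dot H}=-\overline{\det K}$. We now return to the original units. There the two terms are bounded by $C\eps^3r^{-7/2}$ and $C\eps^{7/2}r^{-7/2}$, which are integrable over $\RR^3$.

Let $\psi=\psi_1(t/U)\psi_2(x/U)$. Here $\psi_1$ is supported in $(\frac12,3)$ and equals one on $[1,2]$, while $\psi_2$ is supported in $\{|x|<b/2\}$ and equals one on $\{|x|\le b/4\}$. By (a), a region where $r$ and $t$ are comparable to $U$ contributes $O(U^{-1/5})$ to each integral below. Also $\cE(g_U)=\cE(g)$ for $t\le U$, and this form is integrable. Hence the integral in (d) equals $\int\psi\,\cE(g_U)+o(1)$.

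For $|x|\le bU/4$ we have $\nabla^2\psi=\ddot\psi\,dt^2+\dot\psi\,\nabla^2t$. So \eqref{eq.var}, integrated from $g_0$ to $g_U$, gives
\begin{equation*}
\int\psi\,\cE(g_U)=\int_{U/2}^U\int_{|x|\le bU/4}\big(\dot\psi J+O(U^{-2}r^{-11/5})\big)\,dV_\gamma\,dt+o(1).
\end{equation*}
The second term in the bracket contributes $O(U^{-1/5})$. For each $x$, the integral of a periodic function against $\dot\psi\,dt$ over $[U/2,U]$ tends to its mean. By dominated convergence, all limit points lie within $C\eps^{7/2}$ of $-c_*\eps^3$. This proves (d) with $\Phi=\frac12|c_*|\eps^3$ if $c_*>0$. The choice $c_*<0$ gives the second metric.
\end{proof}

\section{Doubling a convex domain}\label{sect.double}

We need a version of Perelman's gluing lemma \cite{Pe} for non-compact boundaries which also controls $\cE$.

\begin{lemma}\label{lemma.double}
Let $\Omega$ be a four-manifold with boundary, with a $C^2$ metric $g$ such that $\Rc_g>0$ and $\cE(g)>0$. Suppose that $A>0$ and $\langle A,R^\top\rangle>0$ on $\partial\Omega$, and that $I=\int_\Omega\cE(g)+\int_{\partial\Omega}\cB(g)$ is finite. Then the double of $\Omega$ carries smooth metrics, bi-Lipschitz to the doubled metric, with $\Rc>0$, $\cE>0$, and $\int\cE$ arbitrarily close to $2I$.
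\end{lemma}

\begin{proof}
The hypotheses are open in the fine $C^2$ topology, so we may assume that $g$ is smooth. Near the boundary write $g=ds^2+h_s$, with $s\ge0$ and $\partial_sh_s=-2A$ at $s=0$. Let $\psi(\tau)=\frac13(1-\tau)_+^3$, so that $|\psi|,|\psi'|\le\psi''\le2$ for $\tau\ge0$. Let $w$ be the square of a positive function on $\partial\Omega$ which is small in the fine $C^2$ topology. Then $w$, $|\nabla w|^2/w$ and $|\nabla^2w|$ are $o(1)$, by which we mean smaller than any prescribed positive continuous function on $\partial\Omega$. Put
\begin{equation*}
\hat g=g+k,\qquad k=-2w\,\psi(s/w)A,\qquad\mu=1+\psi'(s/w),\qquad\mu'=\partial_s\mu=\psi''(s/w)/w .
\end{equation*}
The tensor $k$ and its first two tangential derivatives are $o(1)\psi''$. Moreover, $\partial_sk=-2\psi'A$, the tangential derivative of $\partial_sk$ is $o(w^{-1/2})\psi''$, and $\partial_s^2k=-2\mu'A$. The Riccati, Gauss and Codazzi equations give
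\begin{equation*}
\hat R^\perp=R^\perp+\mu'(A+o(1)),\quad\hat R^\top=R^\top+(1-\mu^2)\cof A+o(1)\psi'',\quad\hat M=M+o(w^{-1/2})\psi''.
\end{equation*}
Since $\psi''=w\mu'$, we obtain with \eqref{eq.block}
\begin{align*}
\Rc_{\hat g}&=\Rc_g+\mu'\big((\tr A)\,ds^2+A+o(1)\big),\\
\cE(\hat g)&=\cE(g)+\mu'\big(\langle A,R^\top\rangle+3(1-\mu^2)\det A+o(1)\big)\,ds\,d\sigma_g .
\end{align*}
Both are positive. As $\mu$ runs from $0$ to $1$, the last term integrates in $s$ to $\cB(g)+o(1)$. The boundary is totally geodesic for $\hat g$, so the doubled metric is $C^2$. A fine $C^2$ approximation makes it smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.one}]
Let $g$ be the string of Theorem \ref{thm.string}. Given $\beta\ge1$, choose $\theta$ on $[\frac12,\infty)$ with $1\le\theta'(s)\le2s^{1/100}$ and $0\le\theta''\le\theta'/s$, such that $\theta'=\beta$ for large $s$. Put
\begin{equation*}
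\Theta=\theta(\varrho),\qquad\Omega=\{t\ge\Theta(x)\}.
\end{equation*}
With respect to $g_0$, the second fundamental form of $\partial\Omega$ is $A_0=\nabla^2\Theta/(1+|\nabla\Theta|^2)^{1/2}$. By Lemma \ref{lemma.back}(i), its principal curvatures lie between $cr^{-1.04}$ and $Cr^{-0.99}$. The tensor $R_0^\top$ is non-negative and $O(r^{-2})$. Its trace is at least $cr^{-2.01}$, because each tangent space of $\partial\Omega$ contains a plane tangent to $\RR^3$. By (a),
\begin{equation*}
|A-A_0|\le C\eps r^{-1.19},\qquad|R^\top-R_0^\top|\le C\eps r^{-2.2}.
\end{equation*}
These constants do not depend on $\beta$ or $\eps$. We can therefore fix $\eps$, and with it $\Phi$, so that $A>0$ and $\langle A,R^\top\rangle>0$ for every $\beta$.

The metrics $g_U$ and $g_0$ agree outside a compact subset of $\Omega$, so \eqref{eq.CGB} yields
\begin{equation*}
\int_\Omega\cE(g_U)+\int_{\partial\Omega}\big(\cB(g_U)-\cB(g_0)\big)=0 .
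\end{equation*}
The estimates above also give $|\cB(g_U)-\cB(g_0)|\le C_\beta r^{-3.1}$, which is integrable. The part of $\Omega$ outside a thin cone $\{|x|\le bt\}$ contributes $o(1)$ to $\int_{t\ge U}\cE(g_U)$. Letting $U\to\infty$ and using (c) and (d), we get
\begin{equation}\label{eq.gain}
I=\int_\Omega\cE(g)+\int_{\partial\Omega}\cB(g)\ge\int_{\partial\Omega}\cB(g_0)+\Phi,
\end{equation}
and $I$ is finite if the last integral is.

That integral does not change if $\gamma$ is replaced by $\gamma_*$. To see this, apply \eqref{eq.CGB} for both product metrics to $\{\Theta\le t\le2T-\Theta\}$, with $T$ large and the edge rounded off. Now write $\gamma_*=d\rho^2+f^2g_{\Sph^2}$ and $d\Theta/d\rho=\tan\omega$. The principal curvatures are $\omega'\cos\omega$ and, twice, $f'\sin\omega/f$. Thus
\begin{align*}
\int_{\partial\Omega}\cB(g_0)&=4\pi\int_0^\infty\big((1-f'^2)\omega'-2f'f''\sin\omega\cos\omega+2f'^2\omega'\sin^2\omega\big)\,d\rho\\
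&=4\pi\Big[\omega-f'^2\sin\omega\cos\omega\Big]_0^\infty .
\end{align*}
This is finite and tends to $2\pi^2$ as $\beta\to\infty$. By \eqref{eq.gain}, we have $2I>4\pi^2$ for large $\beta$. Since $\Theta$ is smooth and Lipschitz, the double of $\Omega$ is diffeomorphic and bi-Lipschitz homeomorphic to $\RR^4$. Lemma \ref{lemma.double} gives the required metric.
\end{proof}

\section{Many strings and the proof of the main theorem}\label{sect.many}

We use Perelman's gluing lemma \cite{Pe}, see also \cite{BWW}, in the following form. Suppose that two manifolds with $\Rc>0$ have isometric compact boundary components, and that the sum of their second fundamental forms is positive definite. Then the glued metric can be changed in an arbitrarily small neighbourhood of the seam to a smooth metric with $\Rc>0$. The next lemma is a variant of the necks in \cite{Pe,CN}.

\begin{lemma}\label{lemma.neck}
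Let $(h_\tau)_{0\le\tau\le1}$ be a smooth path of metrics on a closed connected manifold $\Sigma^m$, with constant volume and $\Rc>m-1$, and let $\eta>0$. Then $\Sigma\times[0,1]$ has a metric with $\Rc>0$ whose two ends are homothetic to $h_0$ and $h_1$. After rescaling an end to $h_0$ or $h_1$, its principal curvatures for the normal in the direction of increasing $\tau$ lie in $(1,1+\eta)$.
\end{lemma}

\begin{proof}
By Moser's theorem we may assume that the volume form is constant. We may also assume that the path is stationary near its ends and that $\eta$ is small. On $1\le\rho\le e^{1/a}$ consider $d\rho^2+f^2h_{a\log\rho}$, with $f=\rho+\eta\rho^{1-a}$. The shape operator of the slices is $f'/f$ plus a trace-free tensor of size $O(a/\rho)$. Hence
\begin{equation*}
\Rc(\partial_\rho,\partial_\rho)=-mf''/f-O(a^2\rho^{-2})\ge(c\eta a-Ca^2)\rho^{-2}.
\end{equation*}
The mixed components of $\Rc$ are $O(a\rho^{-2})$, and the tangential block is at least $(c-C\eta-Ca)\rho^{-2}$. So $\Rc>0$ for small $a$. Finally, $1<f'<1+\eta$.
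\end{proof}

Let $q=(1+\kappa)^{-1/2}$, so that $\gamma_\infty=d\rho^2+q^2\rho^2g_{\Sph^2}$ with $|x|=q\rho$. The next lemma adapts Perelman's ambient space \cite{Pe} to dimension three. It is essential that $q$ does not depend on $k$.

\begin{lemma}\label{lemma.L}
For every $k$ there is a metric $\gamma_L$ on $L=\Sph^3$, smooth away from $k$ points, with $\Rc\ge c>0$. Near each of these points it has the form $d\rho^2+q^2\sin^2\!\rho\;g_{\Sph^2}$.
\end{lemma}

\begin{proof}
On $\Sph^3$ consider $dy^2+\cos^2y\,dz^2+f(y)^2d\theta^2$, $0\le y\le\frac\pi2$, where $f'(0)=1$ and $f'/f=(1-p)\cot y$. For a small $b>0$ we take
\begin{equation*}
p=p_0(b^{-1}\sin y),\qquad p_0(\xi)=\tfrac14\xi^2(1+\xi^2)^{-5/4}
\end{equation*}
on $[0,1]$, and cut $p$ off to zero near $\frac\pi2$. We have $0\le p_0\le\frac14$ and $\xi p_0'\ge-\frac12p_0$. As $b\to0$, we have $p\to0$ smoothly away from $y=0$, and $f/\sin y\to e^{-1/2}$ there. The sectional curvatures of the coordinate planes are $1$, $1-p$ and
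\begin{equation*}
-f''/f=1-p+p'\cot y+p(1-p)\cot^2y .
\end{equation*}
The last one is at least $1-p+\frac14p\cot^2y$ on $[0,1]$. So all three are positive for small $b$.

Fix $r_0<1/k$ and remove $k$ disjoint balls of radius $r_0$ centred on the circle $\{y=0\}$. Each boundary sphere $\Sigma$ is congruent to $\{\cos y\cos z=\cos r_0\}$ and has principal curvatures $\cot r_0$ and $(1-p)\cot r_0$. The $y$-component of its unit normal is $\tan y\cot r_0$. By the Gauss equation,
\begin{equation*}
K_\Sigma-\cot^2r_0\ge1+p\big(\tfrac14\cot^2y-1-\tfrac54\cot^2r_0\big).
\end{equation*}
The bracket is positive for small $y$, and elsewhere $p\to0$. So for small $b$, after multiplying the metric by $\cot^2r_0$, the sphere $\Sigma$ has $K_\Sigma>1$, principal curvatures at most $1$, and area $4\pi a$ with $a<\frac23\le q^2$.

Write the metric of $\Sigma$ as $d\xi^2/\phi+\phi\,d\theta^2$ on $[-a,a]$, so that $K_\Sigma=-\frac12\phi''$. Linear interpolation of $\phi$ joins the round metric of the same area to this one, with constant area and $K>1$. We glue the neck of Lemma \ref{lemma.neck} into each hole. At its free round end, the product of radius and principal curvature is less than $\sqrt a(1+\eta)<q$. For a small ball about the tip of $d\rho^2+q^2\sin^2\!\rho\;g_{\Sph^2}$ this product is close to $q$, so a rescaled copy of such a ball can be glued in. Finally we rescale the whole metric.
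\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Fix a string $g$, then $k$, then $L$ as in Lemma \ref{lemma.L}. Let $\rho$ be the distance to the conical points. Let $\xi$ be a cut-off function on $L$, equal to one near these points and supported where $\rho$ is small.

We repeatedly use the following form of Taylor's theorem. Let $\mathcal D$ denote the Christoffel symbols, $\Rc$ or $\cE$, and let $j=1$, $2$ or $4$ respectively. Let $g_\infty$ be $\gamma_\infty$ or $dt^2+\gamma_\infty$. On $\{|x|\ge1\}$,
\begin{equation}\label{eq.super}
\mathcal D(g_\infty+h+E)-\mathcal D(g_\infty+h)=\mathcal D(g_\infty+E)-\mathcal D(g_\infty)+O\big(r^{-j}\|h\|_{C^2}\|E\|_{C^2}\big),
\end{equation}
where the norms are taken in rescaled units. On $\{|x|\le1\}$ the metric $g_\infty+h$ will be bounded in $C^2$, and we simply bound the left hand side by $C\|E\|_{C^2}$.

\emph{Step 1: Smoothing the cross-section.} Near each conical point use the coordinate $x$ with $|x|=qR\rho$, and define the smooth metric
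\begin{equation*}
\gamma_R=R^2\gamma_L+\xi\,(\gamma-\gamma_\infty).
\end{equation*}
There $R^2\gamma_L-\gamma_\infty$ is smooth and of size $O(r^2/R^2)$, and $\Rc_{\gamma_L}-\Rc_{\gamma_\infty}=2\gamma_L$. By \eqref{eq.super}, we have $\Rc_{\gamma_R}=\Rc_\gamma+2\gamma_L+O(R^{-2}r^{-\sigma})$ where $\xi=1$. Elsewhere $\Rc_{\gamma_R}=\Rc_{\gamma_L}+O(R^{-2-\sigma})$. Since $\Rc_\gamma\ge cr^{-2-\sigma}$, it follows that $\Rc_{\gamma_R}\ge cR^{-2}$ for $R\ge R_0$.

By Hamilton's theorem \cite{Ha}, the normalised Ricci flow deforms $\gamma_{R_0}$ to a round metric through metrics with $\Rc>0$. So, by first decreasing $R$ to $R_0$, we can join each $R^{-2}\gamma_R$ to a round metric by a path along which
\begin{equation}\label{eq.path}
\Rc\ge c,\qquad c\le\mathrm{vol}\le C,
\end{equation}
with constants independent of $R$.

\emph{Step 2: The end.} For a small $\ell>0$ let $g_C=ds^2+\ell^2s^2\gamma_L$. Near each of the $k$ singular rays use the coordinates $t=s\cos(\ell\rho)$ and $|x|=qs\ell\rho$. Then $s=t+O(|x|^2/t)$ is a smooth homogeneous function of $(t,x)$, independent of $\ell$. With $g_\infty=dt^2+\gamma_\infty$ and $\alpha=\ell\rho$,
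\begin{equation*}
E:=g_C-g_\infty=d(s\sin\alpha)^2-d(s\alpha)^2+q^2\ell^2s^2(\sin^2\!\rho-\rho^2)\,g_{\Sph^2}.
\end{equation*}
This tensor is smooth in $(t,x)$, its components are homogeneous of degree zero, and it is $O(|x|^2/s^2)$. Moreover $\Rc_{g_C}-\Rc_{g_\infty}=2(1-\ell^2)\gamma_L$ and $\cE(g_C)=\cE(g_\infty)=0$. On $\{s\ge T\}$ define
\begin{equation*}
g'=g_C+\xi\,(g^T-g_\infty),\qquad\hat g=e^{2w}g',\qquad w=-s^{-\sigma/2},
\end{equation*}
with one copy of $g^T$ for each ray. We put $r=s$ outside the support of $\xi$. In this step constants may depend on $k$ and $\ell$, but not on $T$.

We apply \eqref{eq.super} with $h=g^T-g_\infty=O(r^{-\sigma})$ where $\xi=1$. Elsewhere $r$ is comparable to $s$, and $g'-g_C=O(s^{-\sigma})$ in the rescaled $C^2$ norm. Using (e), we obtain
\begin{align}
\Rc_{g'}&\ge c\,\gamma_L+\big(cr^{-5/2}-Cs^{-2}r^{-\sigma}\big)g',\label{eq.ric}\\
\nabla^2_{g'}s&=\nabla^2_{g_C}s+\xi\,(\partial_ts)\nabla^2_{g^T}t+O(s^{-1}r^{-\sigma})+O(s^{-2}r^{1-\sigma}),\label{eq.hess}\\
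\cE(g')&=\xi\,\cE(g^T)+O(s^{-2}r^{-2-\sigma}).\label{eq.E}
\end{align}
The first error in \eqref{eq.hess} comes from $\partial_xs=O(|x|/s)$, and its constant is independent of $\ell$.

We have $\Rc_{\hat g}=\Rc_{g'}-2\nabla^2w-(\Delta_{g'}w)g'+O(|dw|^2)$. On the cone, the two middle terms equal $\frac34\sigma^2s^{-2-\sigma/2}ds^2+O(s^{-\sigma/2})\gamma_L$. So \eqref{eq.ric}, \eqref{eq.hess} and (a) give, for large $T$,
\begin{equation*}
\Rc_{\hat g}\ge c\big(r^{-5/2}+s^{-2-\sigma/2}\big)-C\big(s^{-2}r^{-\sigma}+s^{-1-\sigma/2}r^{-5/4}\big).
\end{equation*}
The first error is negligible against $r^{-5/2}$ if $r\le s^{3/4}$, and against $s^{-2-\sigma/2}$ otherwise. The second is $s^{-\sigma/4}$ times the geometric mean of the two positive terms. Hence $\Rc_{\hat g}>0$ for large $T$.

The conformal change alters $\cE$ by at most $Cr^{-2}(|\nabla^2w|+|dw|^2)$. With \eqref{eq.E}, this gives
\begin{equation}\label{eq.Ehat}
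|\cE(\hat g)-\xi\,\cE(g^T)|\le C\big(s^{-2}r^{-2-\sigma}+s^{-2-\sigma/2}r^{-2}+s^{-1-\sigma/2}r^{-13/4}\big).
\end{equation}
The right hand side is integrable, so $\cE(\hat g)$ is integrable by (c).

\emph{Step 3: The cap.} Near the slice $\{s=T\}$ we have $g^T=g_0+2\eps^2n\,dt^2$. On unit vectors tangent to the slice, $dt=O(r/T)$ and hence $\nabla^2_{g^T}t=O(1/T)$. By \eqref{eq.hess}, the principal curvatures of the slice in $\hat g$ are less than $C_0/T$. Here $C_0$ is independent of $\ell$, provided that $T$ is large in terms of $\ell$.

The metric induced by $g'$ on the slice is $\gamma_{\ell T}+2\eps^2\xi n\,dt^2$. Removing the last term linearly changes the curvature by $O(T^{-2})$, again uniformly in $\ell$. For small $\ell$ this is negligible against $\Rc_{\gamma_{\ell T}}\ge c(\ell T)^{-2}$. We continue with the path \eqref{eq.path} and normalise the volume. Thus the slice is joined to a round sphere by metrics of constant volume with $\Rc\ge c(\ell T)^{-2}$. We fix $\ell$ so small that
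\begin{equation*}
c\,\ell^{-2}>2C_0^2\qquad\text{and}\qquad|D|\le1,\quad\text{where }D:=\int_L\big(\tfrac12\ell\,\R_{\gamma_L}-\ell^3\big)dV_{\gamma_L},
\end{equation*}
and then we fix $T$ large.

After multiplying the metric by $(C_0/T)^2$, the path has $\Rc>2$ and the slice has principal curvatures less than one. So the neck of Lemma \ref{lemma.neck} can be glued to it. The round end of the neck has radius less than one. For small $\eta$ it can therefore be closed by a rescaled small geodesic ball of $\Sph^4$. This extends $\hat g$ to a complete metric on $\RR^4$ with $\Rc>0$. It has Euclidean volume growth, since its end is bi-Lipschitz to that of $g_C$.

\emph{Step 4: The total curvature.} For $U>3T$ define $\hat g_U$ in the same way, with $g_U$ in place of $g$ for $t\ge3T$. The estimate \eqref{eq.Ehat} holds for these metrics uniformly in $U$. Hence (c) and (d) give
\begin{equation*}
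\liminf_{U\to\infty}\Big(\int\cE(\hat g)-\int\cE(\hat g_U)\Big)\ge k\Phi .
\end{equation*}
For fixed $U$ and large $s$, the slices of $\hat g_U$ satisfy $|A|\le C/s$ and $|\Rm|\le Cr^{-2}$. After rescaling, they converge smoothly to the unit slice of $g_C$ away from the conical points. Since $\rho^{-2}$ is integrable on $L$, their boundary integrals tend to that of the cone, which is $D$. So $\int\cE(\hat g_U)=4\pi^2-D$ by \eqref{eq.CGB}, and
\begin{equation*}
\int_{\RR^4}\cE(\hat g)\ge4\pi^2-1+k\Phi .
\end{equation*}
The second metric of Theorem \ref{thm.string} gives, with the same cone, a total of at most $4\pi^2+1-k\Phi$. The number $\Phi$ does not depend on $k$. We take $k$ large and let $g_\pm$ be smooth approximations of these two metrics in the fine $C^2$ topology.
\end{proof}

\end{document}
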